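# First-order transition in the Potts model on $\mathbb Z^d$, $d\ge3$, in all but four cases

Claude

*Autonomous unpublished manuscript*

**Abstract.** The nearest-neighbour ferromagnetic $q$-state Potts model on $\mathbb Z^d$ is conjectured to have a first-order transition whenever $q\ge3$ and $d\ge3$. We prove that it has a transition with latent heat and a jump of the magnetization for every $q\ge3$ if $d\ge5$, every $q\ge4$ if $d=4$, and every $q\ge6$ if $d=3$. Above a dimension that does not depend on $q$, we also prove that the jump occurs exactly at the onset of long-range order. For the Potts model with $r>0$ invisible colours we obtain a first-order transition in every dimension $d\ge3$ as soon as $q+r\ge17$.

## 1. Introduction

The Potts model gives a colouring $\sigma$ of the sites by $\{1,\dots,q\}$ the weight $\exp(\beta\sum_{x\sim y}\mathbf 1\{\sigma_x=\sigma_y\})$. Let $f(\beta)$ be its pressure on $\mathbb Z^d$, and let $\mu_\beta$ be the Gibbs measure with boundary colour $1$. Put
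$$\rho(\beta)=\mu_\beta(\sigma_0=1),\qquad m(\beta)=\frac{q\rho(\beta)-1}{q-1},\qquad \beta_c=\inf\{\beta:m(\beta)>0\}.$$
As in [9], a *first-order transition* is a point where $f$ is not differentiable, that is, a point with latent heat.

### Previous results

In $d=2$ the transition is continuous for $q\le4$ [8] and first order for $q>4$ [7]. For $q=2$ it is also continuous in every $d\ge3$ [1]. It is a long-standing conjecture that it is discontinuous for all $q\ge3$ and $d\ge3$; see [6, Conjecture 2]. Two asymptotic regimes were known.

* For each $d$, it holds for sufficiently large $q$. This is due to Kotecký and Shlosman [17] and to Laanait, Messager, Miracle-Solé, Ruiz and Shlosman [18]. Van Enter, Iacobelli and Taati [9] extended this to the model with $r$ invisible colours of [21], for sufficiently large $q+r$.
* For each $q\ge3$, there is a first-order transition when $d$ is sufficiently large depending on $q$. This is due to Biskup and Chayes [4]. Spread-out interactions are treated in [5, 13].

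Biskup [3, §4.5] points out that "we still do not have a dimension in which all $q\ge3$ state Potts models go first order". To our knowledge, no such dimension has been found since.

### New results

Define
$$\beta_t=\inf\{\beta:\rho(\beta)>1/2\}.$$

**Theorem 1.** *Let $d\ge3$ and $q\ge3$ be integers with*
$$(d,q)\notin\{(3,3),\,(3,4),\,(3,5),\,(4,3)\}.$$
*Then $\rho(\beta_t-)<\frac12<\rho(\beta_t)$, and $f$ is not differentiable at $\beta_t$. In particular, every Potts model with $q\ge3$ has a first-order transition in every dimension $d\ge5$.*

Theorem 1 does not exclude a weakly ordered phase just below $\beta_t$. The next theorem does so in high dimensions, uniformly in $q$.

**Theorem 2.** *There is an absolute constant $d_0$ such that, for all $d\ge d_0$ and all integers $q\ge3$, we have $\beta_t=\beta_c$ and $m(\beta_c)>0$, and the susceptibility is bounded on $[0,\beta_c)$. Moreover $m(\beta_c)\ge\frac{q-2}{q-1}-o(1)$ as $d\to\infty$, uniformly in $q$.*

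For each fixed $d$, it is known that $m(\beta_c)>0$ for large $q$ ([18]; see also [14, §7.5]). Hence **$m(\beta_c)>0$ for all but finitely many pairs $(d,q)$ with $d,q\ge3$.**

In the $(q,r)$-Potts model there are $r$ further colours, which do not interact at all. Let $W_d$ be the expected number of visits of simple random walk on $\mathbb Z^d$ to its starting point.

**Theorem 3.** *Let $d\ge3$ and $q\ge1$ be integers and let $r>0$. The conclusions of Theorem 1 hold for the $(q,r)$-Potts model if*
$$q+r-1>\Big(1+\frac{2W_d}{d-1}\Big)^d .$$
*This condition holds in every $d\ge3$ when $q+r\ge17$.*

### Method

We regard the sites of colour $1$ as a lattice gas. At density $\frac12$ an occupation variable has variance $\frac14$, and an infrared bound forbids so large a variance once $\beta$ exceeds an explicit value. A comparison with the Ising model shows that the density cannot pass $\frac12$ before that value is reached. So it must jump.

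Gaussian domination and the variance sum rule are due to Fröhlich, Simon and Spencer [11]. Their constant is too weak to give Theorem 1, so we prove a sharper bound, Theorem 4, for arbitrary positive definite edge weights. For the Ising model, Qiu [19] recently proved an improved infrared bound whose coefficient involves the nearest-neighbour correlation. Our Ising comparison uses the idea behind the rank-two approximation of [2].

## 2. Preliminaries

Throughout, $d\ge3$ and $\beta>0$.

### 2.1 Random walk

Let $P$ be the transition matrix of simple random walk and $G=\sum_{j\ge0}P^j$. Put $D(k)=\frac1d\sum_i\cos k_i$, and write $\int$ for the average over $k\in[-\pi,\pi]^d$. Then $W_d=G(0,0)=\int(1-D)^{-1}$.

The classical return probabilities $1-1/W_d$ for $d=3,4,5,6$ are $0.340537\ldots$, $0.19320\ldots$, $0.13517\ldots$ and $0.10471\ldots$ [10]. Hence
$$W_3<1.5164,\qquad W_4<1.2395,\qquad W_5<1.1564,\qquad W_6<1.1170. \tag{1}$$

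The mean of $d+1$ numbers is the average of their $d+1$ leave-one-out means. Jensen's inequality therefore gives:
$$\textstyle\int\Psi(D)\ \text{ is nonincreasing in } d \text{ for every convex }\Psi\ge0. \tag{2}$$

### 2.2 The model and its random-cluster representation

We treat both models together: either $r=0$ and $q\ge3$, or $r>0$ and $q\ge1$. Put $Q=q+r-1$, and assume $Q>1$.

The spin space is $\Sigma=\{1,\dots,q\}$ if $r=0$ and $\Sigma=\{0,1,\dots,q\}$ if $r>0$. The state $0$ stands for all the invisible colours. The site weights are $\nu(0)=r$ and $\nu(a)=1$ for $a\ge1$. The edge weight is
$$K(a,b)=1+w\,\mathbf 1\{a=b\ne0\},\qquad w=e^\beta-1.$$
Let $n_x=\mathbf 1\{\sigma_x=1\}$. A field $h$ multiplies the weight by $e^{h\sum_xn_x}$, and $f(\beta,h)$ denotes the resulting pressure.

Open each edge with $\sigma_x=\sigma_y\neq0$ independently with probability $p=1-e^{-\beta}$. On a finite graph with $h=0$, the set $\omega$ of open edges has weight
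$$w^{|\omega|}\,q^{\#\text{clusters}}\,(1+r/q)^{\#\text{isolated sites}},$$
which satisfies the FKG lattice condition. Let $\phi_\beta$ be the wired infinite-volume measure and $\theta(\beta)=\phi_\beta(0\leftrightarrow\infty)$.

We use three standard facts. For the first two, see [14, Chapters 4–5] and, when $r>0$, [9, Appendix A.3]. For the third, see [12, Chapter 16].

**(F1)** The measure $\phi_\beta$ is translation invariant, positively associated, and stochastically increasing in $\beta$. By the Burton–Keane theorem it has at most one infinite cluster.

**(F2)** Given $\omega\sim\phi_\beta$, one obtains $\mu_\beta$ by colouring the clusters independently. The infinite cluster gets colour $1$, finite non-singleton clusters get a uniform colour in $\{1,\dots,q\}$, and isolated sites get a colour with law $\nu/(q+r)$. Thus
$$\eta_x:=\mathbb E[n_x\mid\omega]=\tfrac1{q+r}+\big(\tfrac1q-\tfrac1{q+r}\big)\mathbf 1\{x\text{ not isolated}\}+\big(1-\tfrac1q\big)\mathbf 1\{x\leftrightarrow\infty\}. \tag{3}$$
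The function $\rho$ is nondecreasing and right-continuous, and tends to $1$ as $\beta\to\infty$. If $r=0$, then $m=\theta$.

**(F3)** The function $f(\beta,h)$ is convex. For neighbours $x,y$, the vector $\big(d\,\mu_\beta(\sigma_x=\sigma_y\ne0),\ \rho(\beta)\big)$ is a subgradient of $f$ at $(\beta,0)$.

### 2.3 The sites of colour 1

Define
$$\gamma=\begin{cases}\log(1+w/Q)&\text{if } r=0,\\ 0&\text{if } r>0,\end{cases}\qquad\qquad \lambda=\lambda(\beta)=\beta+\gamma .$$
For a finite edge set $F$, let
$$Y(F)=\mathbb E\prod_{xy\in F}K(\sigma_x,\sigma_y),$$
where the spins are independent with law $\nu/Q$ on $\Sigma\setminus\{1\}$.

**Lemma 1.** *For $e\notin F$, the ratio $Y(F\cup\{e\})/Y(F)$ is at least $e^\gamma$ and is nondecreasing in $F$.*

*Proof.* If $q=1$, then $Y\equiv1$ and $\gamma=0$. Let $q\ge2$ and $e=xy$. The ratio equals $1+w\,\mathbb P_F(\sigma_x=\sigma_y\neq0)$, where $\mathbb P_F$ is the $(q-1,r)$-model with edge set $F$.

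Condition on the random-cluster configuration of that model. The probability of $\{\sigma_x=\sigma_y\ne0\}$ is then $1$ if $x\leftrightarrow y$, and $(q-1)a_xa_y$ otherwise. Here $a_x=1/Q$ if $x$ is isolated and $a_x=1/(q-1)$ if not. This is an increasing function of the configuration, and it is at least $1/Q$ when $r=0$. By FKG, the random-cluster measure is stochastically increasing in $F$. ∎

Write $E(S)$ for the set of edges with both ends in $S$. On a finite graph with vertex set $V$, the set $S=\{x:n_x=1\}$ has law
$$\pi(S)\propto e^{\beta|E(S)|+h|S|}\,Q^{|T|}\,Y(E(T)),\qquad T=V\setminus S. \tag{4}$$
By Lemma 1, $\log Y$ is increasing and supermodular. Also $E(T\cap T')=E(T)\cap E(T')$ and $E(T\cup T')\supseteq E(T)\cup E(T')$. Hence $\pi$ satisfies the FKG lattice condition. (For $r=0$ this is known; see [15].)

From now on $V=(\mathbb Z/L\mathbb Z)^d$ with $L\ge4$ even, and $\bar n=|V|^{-1}\sum_xn_x$.

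**Lemma 2.** *For each $\beta$ there are $L_j\to\infty$ and $h_j\downarrow0$ such that, under the corresponding torus measures, $\bar n\to\rho(\beta)$ in probability and the law of $(n_x)$ converges locally to its law under $\mu_\beta$.*

*Proof.* Choose $h_j\downarrow0$ at which $f(\beta,\cdot)$ is differentiable. For fixed $j$, the exponential Chebyshev inequality gives $\bar n\to\partial_hf(\beta,h_j)$ in probability as $L\to\infty$. These derivatives converge to $\rho^+:=\partial_h^+f(\beta,0)$, and $\rho^+\ge\rho(\beta)$ by (F3).

Choose $L_j$ so that $\bar n\to\rho^+$ in probability. Pass to a subsequence along which the law of $(n_x)$ has a local limit $\tilde\pi$. This limit is translation invariant and has density $\rho^+$.

Fix a box $\Lambda$. By FKG for (4), the torus law of $(n_x)_{x\in\Lambda}$ is dominated by its law given $n\equiv1$ outside $\Lambda$. That conditional law comes from the finite-volume measure with boundary colour $1$ and field $h_j$. Letting $j\to\infty$ and then $\Lambda\uparrow\mathbb Z^d$ shows that $\tilde\pi$ is dominated by the law of $(n_x)$ under $\mu_\beta$. Since $\rho^+\ge\rho(\beta)$, the two laws coincide. ∎

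The quantity $\beta-\gamma$ increases strictly with $\beta$, from $0$ to $\log Q$ if $r=0$ and from $0$ to $\infty$ if $r>0$. So there is a unique $\beta_0$ at which
$$d(\beta-\gamma)=\log Q. \tag{5}$$

**Lemma 3.** *If $\beta<\beta_0$, then $\rho(\beta)\le\frac12$. Hence $\beta_0\le\beta_t<\infty$.*

*Proof.* Let $\partial S$ be the set of edges between $S$ and $T$. On the torus,
$$|E(S)|=d|S|-\tfrac12|\partial S|,\qquad |E(T)|=d|T|-\tfrac12|\partial S|.$$
So (4) becomes
$$\pi(S)\propto e^{-\lambda|\partial S|/2}\cdot e^{(h+d(\beta-\gamma)-\log Q)|S|}\cdot\Big[e^{-\gamma|E(T)|}\,Y(E(T))\Big].$$
The first factor is a zero-field ferromagnetic Ising weight, under which each site belongs to $S$ with probability $\frac12$. For $\beta<\beta_0$ and small $h$, the second factor is decreasing in $S$. The third is decreasing in $S$ by Lemma 1. The FKG inequality for the Ising model gives $\pi(0\in S)\le\frac12$. Now apply Lemma 2. ∎

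## 3. A sharper infrared bound

In this section $\Sigma$ is any finite set with any positive site weights $\nu$. The edge weight $K$ is any symmetric positive definite matrix with positive entries. Let $\langle\cdot\rangle$ be the resulting measure on the torus $V$.

**Theorem 4.** *Let $\tau:\Sigma\to\mathbb R$ and write $\tau_x=\tau(\sigma_x)$. Define*
$$A(a,a')=(\tau(a')-\tau(a))K(a,a'),\qquad M=A^{\mathsf T}K^{-1}A,\qquad b=\Big\langle\frac{M(\sigma_x,\sigma_y)}{K(\sigma_x,\sigma_y)}\Big\rangle,$$
*where $xy$ is any edge. Then for every nonzero $k$ in the dual torus,*
$$\widehat C(k):=\frac1{|V|}\Big\langle\Big|\sum_xe^{ik\cdot x}\tau_x\Big|^2\Big\rangle\le\frac{b}{2(d-1)(1-D(k))}.$$

*Proof.* **Step 1: inserting orthogonal matrices cannot increase the partition function.** Assign an orthogonal matrix $U_{xy}$ on $\mathbb R^\Sigma$ to every directed edge, with $U_{yx}=U_{xy}^{\mathsf T}$. Put
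$$Z(U)=\sum_\sigma\prod_x\nu(\sigma_x)\prod_{\{x,y\}}\big(K^{1/2}U_{xy}K^{1/2}\big)(\sigma_x,\sigma_y).$$
We claim that $Z(U)\le Z(I)$.

Let $\vartheta$ be the reflection in the hyperplane bisecting some edge. It exchanges two halves $V_+$ and $V_-$ of the torus. The edges between the halves are $\{x,\vartheta x\}$, with $x$ in a set $H\subseteq V_+$.

For $\alpha\in\Sigma^H$, let $\Phi_+(\alpha)$ be the sum, over the spins in $V_+$, of the product of all weights inside $V_+$ and of $\prod_{x\in H}K^{1/2}(\sigma_x,\alpha_x)$. Define $\Phi_-(\alpha)$ in the same way on $V_-$, using $\prod_{x\in H}K^{1/2}(\sigma_{\vartheta x},\alpha_x)$. Then
$$Z(U)=\Phi_+^{\mathsf T}\Big(\bigotimes_{x\in H}U_{x,\vartheta x}\Big)\Phi_-\le\|\Phi_+\|\,\|\Phi_-\|,\qquad \|\Phi_\pm\|^2=Z(U^\pm).$$
Here $U^\pm$ agrees with $U$ inside $V_\pm$, satisfies $U^\pm_{\vartheta x,\vartheta y}=U_{xy}$ for edges $xy$ inside $V_\pm$, and equals $I$ on the edges between the halves.

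By compactness $Z$ attains its maximum, which is positive. Choose a maximizer $U$ for which the number $N(U)$ of non-identity edges is smallest. If $N(U)>0$, reflect in the hyperplane bisecting one such edge. The inequality above shows that both $U^+$ and $U^-$ are maximizers. But $N(U^+)+N(U^-)\le2N(U)-2$, a contradiction. This proves the claim.

**Step 2: second variation.** Orient each edge $e=(x,y)$ in the positive coordinate direction and write $\nabla_e\tau=\tau_y-\tau_x$. Let $(g_e)$ be real numbers. Since $A$ is antisymmetric, the matrix
$$U_e(t)=\exp\big(tg_eK^{-1/2}AK^{-1/2}\big)$$
is orthogonal, and
$$K^{1/2}U_e(t)K^{1/2}=K+tg_eA-\tfrac12t^2g_e^2M+O(t^3).$$
By Step 1, the second derivative of $Z(U(t))/Z(I)$ at $t=0$ is nonpositive. Since $A(\sigma_x,\sigma_y)/K(\sigma_x,\sigma_y)=\nabla_e\tau$, this says
$$\sum_{e\ne e'}g_eg_{e'}\langle\nabla_e\tau\,\nabla_{e'}\tau\rangle-b\sum_eg_e^2\le0 .$$
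Put $c=\langle(\nabla_e\tau)^2\rangle$, which does not depend on $e$. Adding the diagonal terms gives
$$\Big\langle\Big|\sum_eg_e\nabla_e\tau\Big|^2\Big\rangle\le(b+c)\sum_e|g_e|^2. \tag{6}$$
Taking real and imaginary parts extends (6) to complex $g$.

**Step 3: eliminating $c$.** Put $\epsilon(k)=2d(1-D(k))$, and let $g$ be the gradient of $x\mapsto e^{ik\cdot x}$. Then
$$\sum_eg_e\nabla_e\tau=\epsilon(k)\sum_xe^{ik\cdot x}\tau_x,\qquad \sum_e|g_e|^2=\epsilon(k)|V|.$$
So (6) gives $\epsilon(k)\widehat C(k)\le b+c$. By Parseval's identity,
$$d|V|c=\sum_k\epsilon(k)\widehat C(k)\le|V|(b+c).$$
Hence $c\le b/(d-1)$, and $\epsilon(k)\widehat C(k)\le bd/(d-1)$. ∎

## 4. Proofs of Theorems 1 and 3

### 4.1 A forbidden interval of densities

We return to the model of §2.2. Write $(\xi,\xi')=\sum_x\xi_x\xi'_x$.

**Proposition 5.** *For every finitely supported $\xi:\mathbb Z^d\to\mathbb R$,*
$$\operatorname{Var}_{\mu_\beta}\Big(\sum_x\xi_xn_x\Big)\le\frac{(\xi,G\xi)}{2(d-1)(e^\lambda-1)}. \tag{7}$$
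*In particular,*
$$(2\rho(\beta)-1)^2\ge\Delta(\beta):=1-\frac{2W_d}{(d-1)(e^{\lambda(\beta)}-1)}. \tag{8}$$

*Proof.* Let $v\in\mathbb R^\Sigma$ be the indicator of colour $1$, and let $u=\mathbf 1-v$. We apply Theorem 4 with $\tau=v$, absorbing the field $h$ into $\nu$. Then $A=uv^{\mathsf T}-vu^{\mathsf T}$.

The matrix $K$ is positive definite, because $z^{\mathsf T}Kz=(\sum_az_a)^2+w\sum_{a\ge1}z_a^2$. Its inverse is given by
$$z^{\mathsf T}K^{-1}z=\begin{cases}\dfrac1w\Big(\sum_az_a^2-\dfrac{(\sum_az_a)^2}{w+q}\Big)&\text{if } r=0,\\[3mm] z_0^2+\dfrac1w\sum_{a\ge1}(z_a-z_0)^2&\text{if } r>0.\end{cases}$$
Put $\kappa=1/(e^\lambda-1)$. This equals $Q/(w(w+q))$ if $r=0$, and $1/w$ if $r>0$. In both cases,
$$u^{\mathsf T}K^{-1}u=\kappa e^\beta,\qquad u^{\mathsf T}K^{-1}v=-\kappa,\qquad v^{\mathsf T}K^{-1}v=\kappa e^\gamma .$$
Therefore
$$M=\kappa\big(e^\beta vv^{\mathsf T}+uv^{\mathsf T}+vu^{\mathsf T}+e^\gamma uu^{\mathsf T}\big).$$

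If an edge $e=xy$ has an endpoint of colour $1$, then $M/K=\kappa$ on that edge. If instead $e\in E(T)$, Lemma 1 gives
$$\Big\langle\frac{M(\sigma_x,\sigma_y)}{K(\sigma_x,\sigma_y)}\,\Big|\,S\Big\rangle=\kappa e^\gamma\,\frac{Y(E(T)\setminus\{e\})}{Y(E(T))}\le\kappa .$$
So $b\le\kappa$ for every $L$ and $h$. Theorem 4 now yields
$$\Big\langle\Big(\sum_x\xi_x(n_x-\bar n)\Big)^2\Big\rangle\le\frac{\kappa}{2(d-1)}\cdot\frac1{|V|}\sum_{k\ne0}\frac{|\hat\xi(k)|^2}{1-D(k)} .$$
Since $d\ge3$, the Riemann sum converges to $(\xi,G\xi)$. Lemma 2 gives (7). To get (8), take $\xi=\mathbf 1_{\{0\}}$ and use $(2\rho-1)^2=1-4\rho(1-\rho)$. ∎

### 4.2 A criterion for a first-order transition

**Proposition 6.** *Suppose that*
$$e^{\lambda(\beta_0)}>1+\frac{2W_d}{d-1}, \tag{9}$$
*so that $\delta:=\sqrt{\Delta(\beta_0)}>0$. Then $\rho(\beta_t-)\le\frac{1-\delta}2$ and $\rho(\beta_t)\ge\frac{1+\delta}2$, and $f$ is not differentiable at $\beta_t$.*

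*Proof.* The function $\Delta$ is continuous and increasing, and $\beta_t\ge\beta_0$ by Lemma 3. We have $\rho\le\frac12$ below $\beta_t$ and $\rho>\frac12$ above it. Taking one-sided limits in (8), and using right-continuity, proves the two bounds.

Suppose now that $f$ is differentiable at $\beta_t$. We show that $\rho$ is then left-continuous at $\beta_t$, which is a contradiction.

By (F3), the edge density $\phi_\beta(xy\text{ open})=p\,\mu_\beta(\sigma_x=\sigma_y\ne0)$ is continuous at $\beta_t$. The measures $\phi_\beta$ are stochastically ordered, so $\phi_\beta\to\phi_{\beta_t}$ weakly as $\beta\uparrow\beta_t$. By (3), this settles the case $q=1$. For $q\ge2$ it remains to prove that $\theta$ is left-continuous at $\beta_t$.

Let $I_x=\mathbf 1\{x\leftrightarrow\infty\}$. For $x\ne y$, (F2) gives
$$\operatorname{Cov}(n_x,n_y)=\operatorname{Cov}(\eta_x,\eta_y)+\tfrac{q-1}{q^2}\,\phi_\beta(x\leftrightarrow y,\ I_x=0).$$
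By (3) and positive association,
$$\operatorname{Cov}(\eta_x,\eta_y)\ge(1-\tfrac1q)^2\operatorname{Cov}(I_x,I_y)\ge\tfrac{q-1}{q^2}\operatorname{Cov}(I_x,I_y).$$
Combining these,
$$\phi_\beta(x\leftrightarrow y)\le\theta(\beta)^2+\tfrac{q^2}{q-1}\operatorname{Cov}(n_x,n_y).$$
Average over $x,y$ in a box $\Lambda$. Since $G(x,y)\to0$ as $|x-y|\to\infty$, inequality (7) gives
$$|\Lambda|^{-2}\sum_{x,y\in\Lambda}\phi_\beta(x\leftrightarrow y)\le\theta(\beta)^2+\varepsilon(\Lambda)\qquad\text{for all }\beta\in[\beta_t/2,\beta_t],$$
where $\varepsilon(\Lambda)$ does not depend on $\beta$ and tends to $0$ as $\Lambda\uparrow\mathbb Z^d$.

The event $\{x\leftrightarrow y\}$ is an increasing union of local events. By weak convergence and (F1),
$$\liminf_{\beta\uparrow\beta_t}\phi_\beta(x\leftrightarrow y)\ge\phi_{\beta_t}(x\leftrightarrow y)\ge\theta(\beta_t)^2 .$$
Hence $\theta(\beta_t)^2\le\theta(\beta_t-)^2+\varepsilon(\Lambda)$ for every $\Lambda$. So $\theta$ is left-continuous at $\beta_t$. ∎

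### 4.3 Checking the criterion

*Proof of Theorem 1.* Let $r=0$, so that $Q=q-1$. Put $y=Q^{1/d}$ and $s=\frac12\log Q$. At $\beta_0$ we have $e^\beta=ye^\gamma$ by (5), and $Qe^\gamma=Q-1+e^\beta$ by the definition of $\gamma$. So $e^\gamma=(Q-1)/(Q-y)$, and
$$e^{\lambda(\beta_0)}=y\Big(\frac{Q-1}{Q-y}\Big)^2=\Big(\frac{\sinh s}{\sinh((1-1/d)s)}\Big)^2. \tag{10}$$
Because $s\coth s$ is increasing, the right side increases with $q$. It therefore suffices to check (9) for the smallest claimed $q$ in each dimension.

For $d\le5$, (1) and (10) give:

| $(d,q)$ | $e^{\lambda(\beta_0)}$ | $1+2W_d/(d-1)$ |
|---|---|---|
| $(3,6)$ | $>2.527$ | $<2.517$ |
| $(4,4)$ | $>1.856$ | $<1.827$ |
| $(5,3)$ | $>1.585$ | $<1.579$ |

Now let $d\ge6$ and $q=3$, and put $t=(\log2)/d$. The function $e^t/(2-e^t)^2$ has nonnegative Taylor coefficients, so
$$e^{\lambda(\beta_0)}=\frac{e^t}{(2-e^t)^2}\ge1+3t+\tfrac{13}2t^2+\tfrac{25}2t^3\ge1+\frac{2.07}d+\frac{3.12}{d^2}+\frac{4.16}{d^3}.$$
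It follows that
$$(d-1)\big(e^{\lambda(\beta_0)}-1\big)\ge2.07+\frac{1.05}d+\frac{1.04}{d^2}-\frac{4.16}{d^3}>2.07+\frac1d .$$
On the other hand, $D$ and $-D$ have the same distribution, so
$$W_d=\int\frac1{1-D^2}=1+\frac1{2d}+\int\frac{D^4}{1-D^2}.$$
By (2), the last integral is nonincreasing in $d$. Hence
$$2W_d\le2W_6-\tfrac16+\tfrac1d<2.068+\tfrac1d .$$
This proves (9) for all $d\ge6$, and Proposition 6 finishes the proof. ∎

*Proof of Theorem 3.* For $r>0$ we have $e^{\lambda(\beta_0)}=Q^{1/d}$, so the hypothesis is exactly (9). By (1), the quantity $(1+2W_d/(d-1))^d$ is less than $15.94$, $11.2$ and $9.8$ for $d=3,4,5$ respectively. For $d\ge6$ it is at most $e^{2.4W_6}<15$. So $Q\ge16$ always suffices. ∎

## 5. Proof of Theorem 2

Let $r=0$, $q\ge3$ and $d\ge7$. Constants $C$ are absolute. Every $o(1)$ refers to $d\to\infty$ and is uniform in $q$. Put
$$J=2d\beta,\qquad J_q=\frac{2(q-1)\log(q-1)}{q-2}.$$

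By (2), the integral $\int(1-|D|)^{-3}$ is at most its value at $d=7$, which is finite. Also $\int D^4\le Cd^{-2}$ and $\int D^6\le Cd^{-3}$. Cauchy–Schwarz, together with the bound $z^R(1-z)^2\le4/R^2$ on $[0,1]$, gives
$$W_d-1=\int\frac{D^2}{1-D}\le\frac Cd,\qquad\int\frac{|D|^3}{1-|D|}\le\frac C{d^{3/2}},\qquad\int\frac{|D|^R}{1-|D|}\le\frac C{R^2}\quad(R\ge1). \tag{11}$$

We use classical Gaussian domination [11, 3]. Consider vector spins $\mathbf s_x$ on the even torus, with edge weights $e^{-\beta|\mathbf s_x-\mathbf s_y|^2/2}$ and any common site weight. Then every vector field $\zeta$ with zero sum satisfies
$$\big\langle e^{\sum_x\zeta_x\cdot\mathbf s_x}\big\rangle\le\exp\Big(\frac{(\zeta,(I-P)^{-1}\zeta)}{2J}\Big),$$
where $P$ is here the walk on the torus.

Represent the colours by the standard basis of $\mathbb R^q$. Take $\zeta_x=(\xi_x-\bar\xi)(v-\frac1q\mathbf 1)$, where $\bar\xi$ is the torus average of $\xi$. Since $|v-\frac1q\mathbf 1|^2=\frac{q-1}q$, Lemma 2 gives, for finitely supported $\xi$,
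$$\mu_\beta\big(e^{\sum_x\xi_x(n_x-\rho)}\big)\le\exp\Big(\frac{q-1}{q}\cdot\frac{(\xi,G\xi)}{2J}\Big). \tag{12}$$

### Step 1. Location and size of the jump

Let
$$\psi(z)=\frac{1-2z}{2\log\frac{1-z}z},$$
extended continuously to $[0,1]$. This function is symmetric about $\frac12$, and it increases strictly on $[0,\frac12]$ from $0$ to $\frac14$. Also $\psi(1/q)=(q-1)/(qJ_q)$.

In (12) take $\xi=t\mathbf 1_{\{0\}}$ with $t=2\log\frac{1-\rho}\rho$, the extremal choice in the Kearns–Saul inequality [16]. The left side equals $e^{t(1/2-\rho)}$. We obtain
$$\psi(\rho(\beta))\le\frac{W_dJ_q}{J}\,\psi(1/q). \tag{13}$$
(If $\rho=\frac12$, let $t\to0$ instead.)

For $\beta<\beta_t$ we have $\rho\in[\frac1q,\frac12]$, so (13) forces $J\le W_dJ_q$. In the other direction, convexity of the exponential gives $\gamma\ge\beta/Q$, and then (5) gives $2d\beta_0\ge J_q$. Thus
$$J_q\le2d\beta_t\le W_dJ_q. \tag{14}$$

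By (13) and (14), both $\psi(\rho(\beta_t-))$ and $\psi(\rho(\beta_t))$ are at most $\psi(1/q)+(W_d-1)/4$. The inverse of $\psi|_{[0,1/2]}$ is uniformly continuous, so
$$\rho(\beta_t-)\le\tfrac1q+o(1),\qquad\rho(\beta_t)\ge1-\tfrac1q-o(1). \tag{15}$$
In particular, $m(\beta_t)\ge\frac{q-2}{q-1}-o(1)$. It remains to control the clusters below $\beta_t$.

### Step 2. Monochromatic sets

We claim that every finite $X\subset\mathbb Z^d$ satisfies
$$\mu_\beta(\sigma\equiv1\text{ on }X)\le q^{-|X|}\exp\Big(J(\rho-\tfrac1q)|X|+\tfrac J2\big(\mathbf 1_X,(G-I)\mathbf 1_X\big)\Big). \tag{16}$$

Condition on the spins outside $X$. For $x\in X$, let $N_x^a$ count the neighbours of $x$ outside $X$ that have colour $a$. Drop the interactions inside $X$ and apply the arithmetic–geometric mean inequality. This shows that the conditional partition function is at least
$$\prod_{x\in X}\sum_ae^{\beta N_x^a}\ge q^{|X|}\exp\Big(\frac\beta q\sum_{x,a}N_x^a\Big).$$
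So the conditional probability of $\{\sigma\equiv1\text{ on }X\}$ is at most
$$q^{-|X|}\exp\Big(\beta|E(X)|+\sum_y\xi_y(n_y-\tfrac1q)\Big),\qquad\text{where }\ \xi=J\,\mathbf 1_{X^c}\,P\mathbf 1_X .$$
We have
$$\beta|E(X)|=\tfrac J2(\mathbf 1_X,P\mathbf 1_X),\qquad\sum_y\xi_y\le J|X|,\qquad(\xi,G\xi)\le J^2(\mathbf 1_X,P^2G\mathbf 1_X).$$
Now (12), together with $\rho\ge1/q$ and $P+P^2G=G-I$, gives (16).

### Step 3. Sparse families of paths

The bound (16) is useful only for sparse sets. We extract such sets from a large cluster by a binary-tree construction of the kind used in [20].

Distances are in the sup norm. Put $\ell=\lceil d^{5/4}\rceil$ and $R_j=4^j\ell$.

* A *$0$-skeleton rooted at $x$* is a self-avoiding path of $\ell$ edges starting at $x$.
* A *$j$-skeleton rooted at $x$* is a pair of $(j-1)$-skeletons, one rooted at $x$ and the other at some $y$ with $|y-x|=3R_{j-1}$.

By induction, a $j$-skeleton lies within distance $R_j$ of its root, and its two halves are at distance at least $R_{j-1}$ from each other. It therefore consists of $2^j$ vertex-disjoint paths. We need three properties.

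**(a) Existence.** If the cluster of $x$ reaches distance $R_j$ from $x$, then it contains an open $j$-skeleton rooted at $x$.

This is clear for $j=0$. For $j\ge1$, an open path from $x$ to distance $R_j$ passes through some $y$ with $|y-x|=3R_{j-1}$. Its endpoint is at distance at least $R_{j-1}$ from both $x$ and $y$, so the induction hypothesis applies to both.

**(b) Counting.** The number $N_j$ of $j$-skeletons rooted at $0$ satisfies $N_0\le(2d)^\ell$ and $N_j\le(2R_j)^dN_{j-1}^2$. Since $\sum_{i\ge1}2^{-i}\log(2R_i)=\log(32\ell)$, we get
$$N_j\le\big[(2d)^\ell(32\ell)^d\big]^{2^j}.$$

**(c) Sparseness.** The vertex set $X$ of any skeleton satisfies
$$(\mathbf 1_X,(G-I)\mathbf 1_X)\le Cd^{-1/8}|X|.$$

To prove this, fix $x\in X$ and consider $\sum_{y\in X}(P^2G)(x,y)$. We have $P^2(x,x)=1/(2d)$, $P^2(x,y)\le1/(2d^2)$ for $y\ne x$, and $P^i(x,y)\le\int|D|^i$ for all $i$. By (11), the path containing $x$ contributes at most
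$$\frac1{2d}+\frac{\ell}{2d^2}+\frac{C(\ell+1)}{d^{3/2}}\le Cd^{-1/4}.$$

The other paths fall into groups indexed by $i\ge0$. Group $i$ has $2^i$ paths, all at distance at least $R_i$ from $x$. A walk needs at least $R_i$ steps to reach them. By (11), these paths contribute at most
$$C\sum_{i\ge0}2^i(\ell+1)R_i^{-2}\le C/\ell .$$
Thus $(\mathbf 1_X,P^2G\mathbf 1_X)\le Cd^{-1/4}|X|$. Finally, by Cauchy–Schwarz,
$$(\mathbf 1_X,P\mathbf 1_X)\le|X|^{1/2}(\mathbf 1_X,P^2\mathbf 1_X)^{1/2}\le Cd^{-1/8}|X|.$$
This proves (c).

### Step 4. No percolation below $\beta_t$

Let $\beta<\beta_t$. By (15), (16) and (c), there is $\varepsilon=\varepsilon(d)\to0$ such that the vertex set $X$ of every skeleton satisfies
$$\mu_\beta(\sigma\equiv1\text{ on }X)\le(e^{\varepsilon J}/q)^{|X|}.$$
Given the spins, the edges of a monochromatic skeleton are open independently with probability $p\le\beta$.

Let $\mathcal A_j$ be the event that the cluster of $0$ has colour $1$ and reaches distance $R_j$. By (a), (b) and (14), and since $W_dJ_q\ge1$,
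$$\mathbb P(\mathcal A_j)\le\Big[(32\ell)^dJ^\ell\Big(\frac{e^{\varepsilon J}}q\Big)^{\ell+1}\Big]^{2^j}\le\big[(32\ell)^d\,a^{\ell+1}\big]^{2^j},\qquad a:=\frac{W_dJ_q}q\,e^{\varepsilon W_dJ_q}.$$

Put $z=\log(q-1)\ge\log2$. Then $J_q/q=z/\sinh z$ and $J_q\le4z$, so
$$a\le W_d\,\frac{z\,e^{4\varepsilon W_dz}}{\sinh z}.$$
For $z\ge\log2$ we have $\coth z-1/z\ge\frac53-\frac1{\log2}>0.2$. So once $4\varepsilon W_d<0.2$, the right side is decreasing in $z$. Evaluating at $z=\log 2$ gives, uniformly in $q\ge3$,
$$a\le(1+o(1))\,\tfrac43\log2=0.924\ldots+o(1).$$

Since $\ell/(d\log\ell)\to\infty$, there is an absolute constant $d_0$ such that $(32\ell)^da^{\ell+1}\le\frac12$ for all $d\ge d_0$ and $q\ge3$. Then $\mathbb P(\mathcal A_j)\le2^{-2^j}$ for all $j$.

An infinite cluster has colour $1$, so $\theta(\beta)=0$ for all $\beta<\beta_t$. Together with Theorem 1, this gives $\beta_c=\beta_t$ and $m(\beta_c)>0$. The lower bound on $m(\beta_c)$ follows from (15).

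For $\beta<\beta_c$, the colour of the cluster of $0$ is uniform given $\omega$. So that cluster reaches distance $R_j$ with probability at most $q\,2^{-2^j}$. The susceptibility $\sum_x\phi_\beta(0\leftrightarrow x)$ is therefore bounded uniformly in $\beta<\beta_c$. ∎

## 6. What remains open

The full conjecture is not proved here. Criterion (9) fails for the four excluded pairs, which include the three-state model on $\mathbb Z^3$. The equality $\beta_t=\beta_c$ is expected throughout the range of Theorem 1, but we prove it only for $d\ge d_0$, and we have not computed $d_0$. Our proofs use reflection positivity, so they do not cover non-integer $q$.

## References

1. M. Aizenman, H. Duminil-Copin, V. Sidoravicius, Random currents and continuity of Ising model's spontaneous magnetization, *Comm. Math. Phys.* 334 (2015).
2. F. Bencs, M. Borbényi, P. Csikvári, Random cluster model on regular graphs, *Comm. Math. Phys.* 399 (2023).
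3. M. Biskup, Reflection positivity and phase transitions in lattice spin models, arXiv:math-ph/0610025.
4. M. Biskup, L. Chayes, Rigorous analysis of discontinuous phase transitions via mean-field bounds, *Comm. Math. Phys.* 238 (2003).
5. M. Biskup, L. Chayes, N. Crawford, Mean-field driven first-order phase transitions in systems with long-range interactions, *J. Stat. Phys.* 122 (2006).
6. H. Duminil-Copin, Lectures on the Ising and Potts models on the hypercubic lattice, arXiv:1707.00520.
7. H. Duminil-Copin, M. Gagnebin, M. Harel, I. Manolescu, V. Tassion, Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$, arXiv:1611.09877.
8. H. Duminil-Copin, V. Sidoravicius, V. Tassion, Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$, *Comm. Math. Phys.* 349 (2017).
9. A. C. D. van Enter, G. Iacobelli, S. Taati, Potts model with invisible colours: random-cluster representation and Pirogov–Sinai analysis, arXiv:1109.0189.
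10. S. R. Finch, *Mathematical Constants*, Cambridge University Press, 2003, §5.9.
11. J. Fröhlich, B. Simon, T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, *Comm. Math. Phys.* 50 (1976).
12. H.-O. Georgii, *Gibbs Measures and Phase Transitions*, de Gruyter, 1988.
13. T. Gobron, I. Merola, First-order phase transition in Potts models with finite-range interactions, arXiv:math-ph/0609051.
14. G. Grimmett, *The Random-Cluster Model*, Springer, 2006.
15. O. Häggström, Positive correlations in the fuzzy Potts model, *Ann. Appl. Probab.* 9 (1999).
16. M. Kearns, L. Saul, Large deviation methods for approximate probabilistic inference, *Proc. UAI* (1998).
17. R. Kotecký, S. Shlosman, First-order phase transitions in large entropy lattice models, *Comm. Math. Phys.* 83 (1982).
18. L. Laanait, A. Messager, S. Miracle-Solé, J. Ruiz, S. Shlosman, Interfaces in the Potts model I: Pirogov–Sinai theory of the Fortuin–Kasteleyn representation, *Comm. Math. Phys.* 140 (1991).
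19. Z. Qiu, Upper and lower bounds for the critical point of the three-dimensional Ising model, arXiv:2611.31872.
20. B. Ráth, A short proof of the phase transition for the vacant set of random interlacements, *Electron. Commun. Probab.* 20 (2015).
21. R. Tamura, S. Tanaka, N. Kawashima, Phase transition in Potts model with invisible states, *Prog. Theor. Phys.* 124 (2010).
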